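\documentclass{article}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\D}{\operatorname{D}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\m}{\operatorname{m}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\V}{\operatorname{V}}

\newcommand{\prf}{\noindent\textit{Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}

\numberwithin{equation}{section}

\title{Distinguishing graphs with infinite motion\\ by random colorings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A labeling of a graph is distinguishing if no automorphism other than the identity preserves it. Babai proved Tucker's conjecture that every locally finite, connected graph with infinite motion has a distinguishing $2$-coloring. We prove that almost every $2$-coloring of such a graph is distinguishing, as conjectured by Lehner. We also determine how much bias is allowed: independent labels with distribution $(p_1,p_2,\ldots)$ are almost surely distinguishing for all these graphs if and only if $\sum_i p_i^2\leq 1/\sqrt2$. The condition remains sufficient if the distribution varies from vertex to vertex, and for all countable graphs with infinite motion and locally compact automorphism group. In contrast to Babai's proof, ours does not use the classification of finite simple groups. \smallskip

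\noindent\textbf{Keywords:} Distinguishing number, infinite motion, random colorings, permutation groups. \smallskip

\noindent\textbf{MSC classes:} 05C25, 05C63, 05C15, 20B27, 60C05.
\end{abstract}

\section{Introduction}

A labeling of the vertices of a graph $G$ is \emph{distinguishing} if the identity is the only automorphism that preserves it. Such labelings were studied by Babai \cite{ba-77} and by Albertson and Collins \cite{alco-96}, who called the smallest possible number of labels the \emph{distinguishing number} $\D(G)$.

For infinite graphs, much of the work on this number concerns graphs with \emph{infinite motion}, in which each nontrivial automorphism moves infinitely many vertices. The Infinite Motion Conjecture of Tucker \cite{tu-11} says that $\D(G)\leq2$ whenever such a graph is locally finite and connected. Cuno, Imrich, and Lehner \cite{cuimle-14} proved it for graphs of growth $o(n^2/\log_2n)$, and Lehner \cite{le-16} for growth $O(2^{(1-\varepsilon)\sqrt n/2})$. Babai \cite{ba-22} then proved it in full, using the classification of finite simple groups. Building on his result, Lehner \cite{le-22} treated all locally compact permutation groups, and Lei, Wang, and Zhao \cite{lewazh-26} showed that the colors can be taken from arbitrary lists of size two.

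All these proofs construct special colorings. For finite graphs with large motion, on the other hand, one simply colors each vertex by tossing a fair coin \cite{rusu-98}. In 2013 Lehner \cite{le-13} conjectured that this also works for infinite graphs.

\medskip
\textbf{The Random Coloring Conjecture of Lehner.} \emph{A uniformly random $2$-coloring of a locally finite, connected graph with infinite motion is almost surely distinguishing.}
\medskip

He verified this for several classes of graphs, among them those with countable automorphism group. In general he showed that the stabilizer of a random coloring is almost surely nowhere dense and of Haar measure zero. To our knowledge the conjecture has remained open.

We prove it in a sharp form. Suppose that the vertices $v$ receive independent labels $c(v)$ such that
\begin{equation}
\label{eq:main}
\sum_i\Pr[c(v)=i]^2\leq\frac1{\sqrt2}\qquad\text{for every }v.
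\end{equation}
Then $c$ is almost surely distinguishing, see Theorem \ref{thm:main}. By Theorem \ref{thm:example} the constant $1/\sqrt2$ is best possible, even for $6$-regular graphs. In particular, a coin that shows black with probability $p$ works for all locally finite, connected graphs with infinite motion if and only if
\[
\left|p-\tfrac12\right|\leq\tfrac12\sqrt{\sqrt2-1}=0.3217\ldots
\]
Uniform choices from lists of size two satisfy (\ref{eq:main}), so the Infinite Motion Conjecture and its list version follow. Our proof does not depend on the classification of finite simple groups. This confirms Babai's expectation \cite{ba-22} that the classification can be avoided.

Unlike the existence theorems, the Random Coloring Conjecture does not extend to permutation groups, as we show in Section \ref{sec:groups}. What does hold for compact groups with infinite motion is that a random labeling almost surely breaks everything outside one fixed solvable subgroup. Here we follow Babai's plan of passing first to solvable groups and then to bounded derived length, but each step has to be carried out for typical labelings. The necessary results on finite groups are in Section \ref{sec:finite}. The edges of the graph and the constant $1/\sqrt2$ only enter in Section \ref{sec:graphs}, where we deal with abelian groups.

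\section{Preliminaries}

We write $\mathbb N=\{1,2,3,\ldots\}$. A \emph{labeling} of a finite or countable set $\Omega$ is a map $l\colon\Omega\to\mathbb N$, and a \emph{$2$-coloring} is a labeling with values in $\{1,2\}$. For finite $E\subseteq\Omega$ we put $l(E)=\sum_{v\in E}l(v)$.

A permutation $g$ of $\Omega$ \emph{preserves $l$ on $E$} if $l(gv)=l(v)$ for all $v\in E$. It \emph{preserves} $l$ if this holds for $E=\Omega$, and it \emph{almost preserves} $l$ if this holds for some $E$ with finite complement. The set of points moved by $g$ is $\supp(g)$, and its cardinality is the \emph{motion} $\m(g)$. A permutation group has \emph{infinite motion} if all its nontrivial elements do.

Let $P$ be a permutation group on $\Omega$. The stabilizers of a point $v$, a set $E$, and a labeling $l$ are denoted by $P_v$, $P_E$, and $P_l$. We write $P_{(E)}$ for the pointwise stabilizer of $E$, and $P^E$ for the group that $P_E$ induces on $E$. The terms of the derived series are $P=P^{(0)},P^{(1)},\ldots$ A \emph{section} of $P$ is a group isomorphic to a quotient of a subgroup of $P$. We call a finite group \emph{monolithic} if it has exactly one minimal normal subgroup $M$ and $M$ is nonabelian. In this case $[M,M]=M$.

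Permutation groups on countable sets carry the topology of pointwise convergence. Such a group is \emph{compact} if and only if it is closed and all its orbits are finite. It is \emph{locally compact} if and only if it is closed and the pointwise stabilizer of some finite set has only finite orbits, see \cite{le-22}. The automorphism group of a locally finite, connected graph is locally compact, because the stabilizer of a vertex preserves the spheres around it.

A \emph{random labeling} of $\Omega$ is a family $c=(c(v))_{v\in\Omega}$ of independent random variables with values in $\mathbb N$. They need not have the same distribution. For $0<a<1$ we call $c$ \emph{$a$-bounded} if $\Pr[c(v)=i]\leq a$ for all $v$ and $i$. Condition (\ref{eq:main}) implies that $c$ is $2^{-1/4}$-bounded.

\begin{lem}
\label{lem:sums}
Let $c$ be an $a$-bounded random labeling of $\Omega$, and let $E,E'\subseteq\Omega$ be finite and nonempty.
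\begin{enumerate}
\item[\rm(i)] The sum $c(E)$ takes each value with probability at most $a$, and also with probability at most $\kappa/\sqrt{(1-a)|E|}$, where $\kappa$ is an absolute constant.
\item[\rm(ii)] If $E\neq E'$, then $\Pr[c(E)=c(E')]\leq a$.
\item[\rm(iii)] A permutation of finite motion $m$ preserves $c$ with probability at most $a^{m/2}$.
\end{enumerate}
\end{lem}

\prf The second bound in (i) is the Kolmogorov--Rogozin inequality \cite{ro-61}. For the first bound and for (ii), condition on all labels except that of one point of $E$, respectively of the symmetric difference of $E$ and $E'$. For (iii), note that $c$ is constant on a cycle of length $j\geq2$ with probability at most $a^{j-1}\leq a^{j/2}$. \qed

We use the following known facts, none of which depends on the classification of finite simple groups. Part (i) is due to Babai \cite{ba-81,ba-82} and part (ii) to Dixon \cite{di-67}. For (iii) and (iv) see \cite{dimo-96}.

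\begin{thm}
\label{thm:facts}
The following hold for permutation groups on finite sets.
\begin{enumerate}
\item[\rm(i)] The primitive groups of degree $n$ that do not contain the alternating group $A_n$ have order at most $e^{o(n)}$.
\item[\rm(ii)] A solvable group of degree $n$ has order at most $24^{(n-1)/3}<3^n$.
\item[\rm(iii)] Let $V$ be a minimal normal subgroup of a primitive group $P$. If $V$ is abelian, then the domain can be identified with $\mathbb F_q^t$, $q$ prime, so that $P$ consists of affine maps. If $P$ has a second minimal normal subgroup $V'$, then $V$ and $V'$ are nonabelian and regular, and $V$ is the centralizer of $V'$.
\item[\rm(iv)] Any two permutations $g,h$ satisfy $\m([g,h])\leq3\,|\supp(g)\cap\supp(h)|$.
\end{enumerate}
\end{thm}

By (iii), a solvable primitive group of degree $m\geq2$ is affine. Its order is therefore at most $m^{1+\log_2m}$, and each of its nontrivial elements moves at least $m/2$ points.

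\section{Finite permutation groups}
\label{sec:finite}

In this section $P$ is a permutation group on a finite set $\Omega$, $c$ is an $a$-bounded random labeling of $\Omega$, and $\psi\colon P\to Q$ is an epimorphism with kernel $N$. We ask what can be said about $Q$ if
\[
\theta=\Pr[\psi(P_c)=Q]
\]
is large. Lemmas \ref{lem:primitive} and \ref{lem:larger} deal with monolithic $Q$, and Lemma \ref{lem:length} with solvable $P$. We begin with two general bounds. The first rests on the usual estimate for the zeros of a polynomial, compare \cite{sc-80}.

\begin{lem}
\label{lem:poly}
If $\psi(P_E)\neq Q$ for some $k$-element set $E\subseteq\Omega$, then $\theta\leq1-(1-a)^k$.
\end{lem}

\prf Choose $g\in P\setminus NP_E$, and let $\mathcal O$ be the orbit of $E$ under $N$. Then $g\mathcal O$ is a different orbit of $N$. Consider the polynomial
\[
f=\sum_{F\in\mathcal O}\prod_{v\in F}x_v-\sum_{F\in g\mathcal O}\prod_{v\in F}x_v\,.
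\]
If $\psi(P_c)=Q$, then some element of $gN$ preserves $c$. It maps $\mathcal O$ onto $g\mathcal O$, so $f$ vanishes at $x_v=c(v)$.

Condition on the labels outside $E$. As $f$ is homogeneous of degree $k$, there remains a multilinear polynomial in $k$ variables in which the product of all variables has coefficient $1$. Such a polynomial is nonzero with probability at least $(1-a)^k$. Indeed, by induction the coefficient of the last variable is nonzero with probability at least $(1-a)^{k-1}$, and then at most one value of that variable gives zero. \qed

\begin{lem}
\label{lem:block}
Let $\mathcal B$ be a $P$-invariant partition of $\Omega$ and $B\in\mathcal B$. Let $P_{B,c}$ be the group of those elements of $P_B$ that preserve $c$ on $B$. Then
\[
\theta\leq\max\bigl\{a,\ \Pr[\psi(P_{B,c})=Q]\bigr\}\,.
\]
\end{lem}

\prf The group $P$ acts on the pairs $(B',l)$, where $B'\in\mathcal B$ and $l$ is a labeling of $B'$. Call the orbits of $N$ on these pairs \emph{types}. Then $Q\cong P/N$ acts on the types. Let $\tau(B')$ be the type of $(B',c|_{B'})$. Notice that $Q$ fixes $\tau(B)$ if and only if $\psi(P_{B,c})=Q$.

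If $\psi(P_c)=Q$, then the formal sum $\sum_{B'\in\mathcal B}\tau(B')$ is $Q$-invariant. Condition on the labels outside $B$, and let $T$ be the set of values of $\tau(B)$ that make this sum invariant. If $|T|\leq1$, then $\Pr[\tau(B)\in T]\leq a$, because $\tau(B)$ determines $c(B)$. If $\tau_1,\tau_2$ are distinct members of $T$, then $\tau_1-\tau_2$ is invariant, so $Q$ fixes both. Hence, for $|T|\geq2$, we have $\Pr[\tau(B)\in T]\leq\Pr[\psi(P_{B,c})=Q]$. The last probability is not affected by the conditioning. \qed

Babai \cite[Theorem 1.3]{ba-22} proved that $\psi(P_E)\neq Q$ for some set $E$ whenever $Q$ is nonabelian and simple. He reduced the problem to primitive groups and then used the classification. The next lemma is a probabilistic form of such a reduction. Its last step combines Bochert's commutator argument (see \cite{dimo-96}) with the union bound of \cite{canesa-84}.

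\begin{lem}
\label{lem:primitive}
There are $n_0\in\mathbb N$ and $\varepsilon_0>0$, depending only on $a$, with the following property. If $Q$ is monolithic and $\theta>1-\varepsilon_0$, then some section of $P$ is a primitive group of degree at most $n_0$ and has an epimorphism onto $Q$ that maps the stabilizer of every subset of its domain onto $Q$.
\end{lem}

\prf By Theorem \ref{thm:facts}(i) there is an $n_0\geq4$ such that every primitive group of degree $n>n_0$ that does not contain $A_n$ has order at most $\frac12a^{-n/6}$. Put $\varepsilon_0=\min\{\frac12,(1-a)^{n_0}\}$, and note that $1-\varepsilon_0\geq a$.

Consider all sections of the given group, together with a faithful action on a finite set, an epimorphism onto $Q$, and an $a$-bounded random labeling, such that $\theta>1-\varepsilon_0$. We may assume that $(P,\Omega,\psi,c)$ has the smallest degree $n=|\Omega|$ among these. Let $M$ be the minimal normal subgroup of $Q$. Every nontrivial normal subgroup of $Q$ contains $M$.

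\smallskip
\emph{The groups $P$ and $N$ are transitive.} Suppose that $\Omega$ is the disjoint union of nonempty invariant sets $\Omega_1$ and $\Omega_2$. The normal subgroups $P_{(\Omega_1)}$ and $P_{(\Omega_2)}$ commute, so their images cannot both contain $M$. Thus $\psi$ factors through $P^{\Omega_1}$, say. Restriction to $\Omega_1$ does not decrease $\theta$, which contradicts minimality. So $P$ is transitive. Since $\theta>a$, Lemma \ref{lem:poly} gives $\psi(P_v)=Q$ for every point $v$. Hence $P=NP_v$, and $N$ is transitive.

\smallskip
\emph{The group $P$ is primitive.} Suppose that $\mathcal B$ is a nontrivial block system, and let $R$ be the kernel of the action on $\mathcal B$. If $R\leq N$, we can pass to the action of $P/R$ on $\mathcal B$ with the labels $c(B)$. These are independent and $a$-bounded, and $P_c$ preserves them, so this contradicts minimality. Therefore $\psi(R)\geq M$.

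Let $B\in\mathcal B$. As $P_B$ contains a point stabilizer, $\psi(P_B)=Q$. If $P_{(B)}\leq N$, then $\psi$ induces an epimorphism $P^B\to Q$, and Lemma \ref{lem:block} contradicts minimality. Therefore $\psi(P_{(B)})\geq M$.

The groups $R$ and $P_{(B)}$ normalize each other, so $[R,P_{(B)}]\leq R_{(B)}$ and $\psi(R_{(B)})\geq[M,M]=M$. In the same way, if the images of two normal subgroups of $R$ contain $M$, then so does the image of their intersection. But the groups $R_{(B)}$, $B\in\mathcal B$, are normal in $R$ and have trivial intersection, a contradiction.

\smallskip
\emph{The degree is at most $n_0$.} Choose $g\in P\setminus N$ with the smallest motion $m$. The conjugates of $\psi(g)$ generate a group that contains $M$, so $g$ has a conjugate $h$ with $[\psi(g),\psi(h)]\neq1$. Since $N$ is transitive, the average of $|\supp(g)\cap u\supp(h)|$ over $u\in N$ is $m^2/n$. All commutators $[g,uhu^{-1}]$ lie outside $N$. Theorem \ref{thm:facts}(iv) now yields $m\leq3m^2/n$, that is, $m\geq n/3$. By Lemma \ref{lem:sums}(iii),
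\[
\tfrac12<\theta\leq\Pr[P_c\not\leq N]\leq|P|\,a^{n/6}\,.
\]
If $n>n_0$, this forces $P\geq A_n$. Then the nontrivial normal subgroup $N$ also contains $A_n$, and $|Q|\leq2$, which is impossible. So $n\leq n_0$.

\smallskip
Finally, $\theta>1-(1-a)^{n_0}$, and Lemma \ref{lem:poly} shows that $\psi(P_E)=Q$ for every $E\subseteq\Omega$. \qed

We do not need to rule out these finitely many primitive groups. It will be enough that each of them leads to a larger monolithic group.

\begin{lem}
\label{lem:larger}
Let $P$ be primitive and $Q$ monolithic. If $\psi(P_E)=Q$ for every $E\subseteq\Omega$, then $P$ has a monolithic quotient of order greater than $|Q|$.
\end{lem}

\prf A point stabilizer is a proper subgroup that maps onto $Q$, so $N\neq1$. Let $V\leq N$ be a minimal normal subgroup of $P$.

Suppose first that $V$ is abelian, so that $P$ consists of affine maps of $\Omega=\mathbb F_q^t$. Choose subspaces $\{0\}=U_0\subset U_1\subset\cdots\subset U_t=\Omega$ with $\dim U_i=i$. The \emph{level} of a point is the least $i$ such that it lies in $U_i$. Let $E$ be the set of points of even level. Put $i_0=2$ if $q=2$, and $i_0=1$ otherwise.

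For $i_0<i\leq t$, consider the points of $U_i$ whose level has the parity of $i-1$. They lie in $U_{i-1}$ and form more than half of it, since they include the points of level $i-1$ and, if $q=2$, a point of level $i-3$. Their affine hull is therefore $U_{i-1}$. By descending induction, $P_E$ stabilizes every $U_i$ with $i\geq i_0$. So the linear parts of its elements are block triangular, with diagonal blocks in $\GL(1,q)$ or $\GL(2,2)$. Hence $P_E$ is solvable, contrary to $\psi(P_E)=Q$.

Thus $V$ is nonabelian. If it is the only minimal normal subgroup, then $P$ itself is the required quotient. Otherwise let $V'$ be another one. Its image in $P/V$ is a nonabelian minimal normal subgroup. If $gV$ centralizes this image, then $[g,V']\leq V\cap V'=1$, and $g\in V$ by Theorem \ref{thm:facts}(iii). Since distinct minimal normal subgroups commute, $P/V$ is monolithic.

It remains to exclude $N=V$. In that case $N$ is regular, so $P_v\cong Q$. For every $w\neq v$ we get
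\[
|P_v|=|Q|\leq|P_{\{v,w\}}|\leq2\,|P_v\cap P_w|\,.
\]
All orbits of $P_v$ then have at most two points. So $P_v$ is abelian, a contradiction. \qed

We turn to solvable groups. For these, Babai \cite{ba-22} showed that \emph{some} set has a stabilizer with orbits of bounded size, and hence of bounded derived length. See Sabatini \cite{sa-24} for explicit bounds. We shall need a bound for $Q$ that uses only the probability $\theta$.

On an orbit of $P$, choose a maximal chain of block systems, leading from the partition into singletons to the partition with one part. If $B$ is a block of the chain with $|B|>1$, its \emph{children} are the blocks of the preceding system that it contains. They have equal size, and $P_B$ permutes them primitively.

\begin{lem}
\label{lem:atoms}
There is a $\gamma>0$, depending only on $a$, such that, for every solvable transitive group $P$ of degree $n$ and every labeling $l$,
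\[
\Pr[\,c=l\circ g\text{ for some }g\in P\,]\leq e^{-\gamma n}\,.
\]
\end{lem}

\prf By Lemma \ref{lem:sums}(i) there is an $r\in\mathbb N$ such that a sum of more than $r$ labels takes no value with probability above $1/9$. The event in question implies $c(\Omega)=l(\Omega)$, so its probability is at most $a$. This settles the case $n\leq r$.

Let $n>r$, and let $\mathcal B$ be the first system in the chain whose blocks have size $b>r$. Each of them has $m\geq b/r$ children. For $B,B'\in\mathcal B$ consider the event that $c$ agrees on $B$ with $l\circ g$ for some $g\in P$ with $gB=B'$. It depends only on $c|_B$ and implies $c(B)=l(B')$. Moreover, the elements $g$ with $gB=B'$ induce at most $m^{1+\log_2m}$ bijections between the children of $B$ and those of $B'$, and each bijection prescribes the sum of $c$ over every child of $B$. The probability of the event is therefore at most
\[
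\beta=\min\bigl\{\tfrac19,\ m^{1+\log_2m}a^m\bigr\}\,.
\]
There is a $\delta>0$, depending only on $a$, such that this minimum is at most $e^{-2\delta m}$ for all $m\in\mathbb N$. Hence $3\beta\leq\sqrt\beta\leq e^{-\delta b/r}$.

By Theorem \ref{thm:facts}(ii), $P$ induces at most $3^{n/b}$ permutations of $\mathcal B$. Summing over them and using the independence of the blocks, we obtain the bound $(3\beta)^{n/b}\leq e^{-\delta n/r}$. \qed

In the next proof we compare the support of a term of the derived series of $P_c$ with a random set of density $1/2$, and then use that groups with disjoint supports commute. This last idea is modeled on the no-cloning argument for the quantum erasure channel \cite{bedism-97}.

\begin{lem}
\label{lem:length}
There is a $d\in\mathbb N$, depending only on $a$, such that $Q^{(d)}=1$ whenever $P$ is solvable and $\theta>1/2$.
\end{lem}

\prf Fix a maximal chain of block systems on every orbit. By a block we mean a block of one of these chains. Call a block $B$ with $m\geq2$ children \emph{bad} if some element of $P_B$ preserves $c$ on $B$ and permutes the children nontrivially. This depends only on $c|_B$.

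A nontrivial permutation $\sigma$ of the children that is induced by $P_B$ moves at least $m/2$ of them. So we can select at least $m/6$ disjoint pairs $\{D,\sigma D\}$ of distinct children. Given $c|_{\sigma D}$, the labelings $(c\circ g)|_D$ with $g\in P$ and $gD=\sigma D$ form one orbit of the solvable transitive group $P^D$. By Lemma \ref{lem:atoms}, $c|_D$ is one of them with probability at most $e^{-\gamma|B|/m}$. Different pairs are independent. Summing over $\sigma$ we get
\[
\Pr[B\text{ is bad}]\leq|B|^{1+\log_2|B|}\,e^{-\gamma|B|/6}\,.
\]
Choose $r\in\mathbb N$, depending only on $a$, so large that the right side is at most $8^{-|B|/r}$ whenever $|B|>r$. Blocks with more than $r$ points are \emph{large}, and minimal large blocks are \emph{cells}. Distinct cells are disjoint, and every large block is a union of cells. If $B$ consists of $k$ cells, then $|B|>kr$, so
\begin{equation}
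\label{eq:bad}
\Pr[B\text{ is bad}]\leq8^{-k}\,.
\end{equation}

Given a finite set, let $Z_\rho$ be the random subset that contains each element independently with probability $\rho$. Call a random subset $X$ \emph{$\rho$-dominated} if $\Pr[X\in\mathcal U]\leq\Pr[Z_\rho\in\mathcal U]$ for every family $\mathcal U$ that is closed under taking supersets. This property persists when $\rho$ is increased. A union of independent $\rho$-dominated subsets of disjoint sets is $\rho$-dominated, as one sees by replacing them with copies of $Z_\rho$ one at a time.

For a large block $B$, let $X_B$ be the set of cells that lie in some bad large block $B'\subseteq B$. We claim that, as a subset of the $k$ cells of $B$,
\begin{equation}
\label{eq:dom}
X_B\text{ is $\rho_k$-dominated, where }\rho_k=\tfrac12-2^{-k-1}\,.
\end{equation}
For $k=1$ this follows from (\ref{eq:bad}). Let $k\geq2$. The children $D$ of $B$ are large and have fewer than $k$ cells, the sets $X_D$ are independent, and $X_B$ is their union unless $B$ is bad. By induction, every family $\mathcal U$ as above satisfies
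\[
\Pr[X_B\in\mathcal U]\leq\Pr[Z_{\rho_{k-1}}\in\mathcal U]+8^{-k}\,.
\]
We may assume that $\mathcal U$ contains some subsets but not all. Then there are a set $S\notin\mathcal U$ and a cell $z$ with $S\cup\{z\}\in\mathcal U$. Give the cells independent uniform values in $[0,1]$, and realize $Z_\rho$ as the set of cells with value at most $\rho$. Then
\begin{align*}
\Pr[Z_{\rho_k}\in\mathcal U]-\Pr[Z_{\rho_{k-1}}\in\mathcal U]
&\geq\Pr[Z_{\rho_{k-1}}=S,\ Z_{\rho_k}=S\cup\{z\}]\\
&=(\rho_k-\rho_{k-1})\,\rho_{k-1}^{|S|}\,(1-\rho_k)^{k-1-|S|}\\
&\geq2^{-k-1}4^{1-k}>8^{-k}\,.
\end{align*}
This proves (\ref{eq:dom}). Since the orbits are labeled independently, the set $X$ of all cells that lie in a bad large block is $\frac12$-dominated.

Let $t$ be an upper bound for the derived length of the solvable groups of degree at most $r$. For a set $S$ of cells, let $P[S]$ be the group of those elements of $P$ whose support lies in the union of $S$. Suppose that a point $v$ lies in no cell of $X$. Then no large block containing $v$ is bad. Descending from the orbit of $v$ through these blocks, we see that $P_c$ stabilizes a block of size at most $r$ that contains $v$. So $(P_c)^{(t)}$ fixes $v$. This shows that $(P_c)^{(t)}\leq P[X]$.

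Now let $\mathcal U$ consist of all $S$ with $\psi(P[S])\geq Q^{(t)}$. If $\psi(P_c)=Q$, then $X\in\mathcal U$. Hence $\Pr[Z_{1/2}\in\mathcal U]\geq\theta>1/2$, and $\mathcal U$ contains some set $S$ together with its complement $S'$. The groups $P[S]$ and $P[S']$ commute, and both of their images contain $Q^{(t)}$. So $Q^{(t)}$ is abelian, and we can take $d=t+1$. \qed

\section{Permutation groups with infinite motion}
\label{sec:groups}

From now on $\Omega$ is countably infinite. A random $2$-coloring need not break a compact group with infinite motion. To see this, place two points on every edge of the $4$-regular tree. For each set of edges that has even degree at every vertex, take the permutation that swaps the two points on each of its edges. These permutations form a compact abelian group. It has infinite motion, because a finite forest with an edge has a leaf. Each edge is monochromatic with probability $1/2$, which exceeds the critical probability $1/3$ for percolation on this tree. So there is almost surely a two-sided infinite path of monochromatic edges, and the corresponding permutation preserves the coloring.

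We show that the groups that survive in this way are always solvable. First we reduce from locally compact to compact groups, using the decomposition from \cite{le-22}.

\begin{lem}
\label{lem:compact}
Let $\Gamma$ be a locally compact permutation group on $\Omega$, and $c$ an $a$-bounded random labeling. Then $\Gamma$ has compact subgroups $C_1,C_2,\ldots$ whose union almost surely contains $\Gamma_c$.
\end{lem}

\prf Let $H$ be the pointwise stabilizer of a finite set, chosen so that its orbits $O_1,O_2,\ldots$ are finite. Let $C_n$ consist of all $g\in\Gamma$ with $gO_i=O_i$ for every $i\geq n$. This is a closed group with finite orbits, so it is compact.

If $g\in\Gamma$ lies in no $C_n$, then $gO_i\neq O_i$ for infinitely many $i$. Each point lies in at most two of the finite sets $O_i\cup gO_i$, so we can select infinitely many such $i$ for which these sets are pairwise disjoint. If an element of $gH$ preserves $c$, then $c(O_i)=c(gO_i)$ for all $i$. By Lemma \ref{lem:sums}(ii) and independence, this has probability $0$. As $H$ has only countably many cosets, the lemma follows. \qed

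Instead of the stabilizer of $c$ we now consider the larger group of elements that almost preserve $c$. It does not change when finitely many labels are changed, and so Kolmogorov's zero-one law applies to its closure.

\begin{thm}
\label{thm:solvable}
Let $\Gamma$ be a compact permutation group on $\Omega$ with infinite motion, and $c$ an $a$-bounded random labeling. Let $L$ be the group of all elements of $\Gamma$ that almost preserve $c$. Then there is a closed, nonrandom subgroup $K\leq\Gamma$ such that, almost surely, $L$ is a dense subgroup of $K$. Moreover, $K^{(d)}=1$, where $d$ depends only on $a$.
\end{thm}

\prf Let $F_1\subset F_2\subset\cdots$ be finite invariant sets with union $\Omega$, and let $L_j$ be the group of elements of $\Gamma$ that preserve $c$ on $\Omega\setminus F_j$. Then $L$ is the union of the increasing sequence $L_1,L_2,\ldots$

By compactness, the labelings for which a given permutation of $F_i$ belongs to $(L_j)^{F_i}$ form a closed subset of $\mathbb N^\Omega$. So $L^{F_i}$ is a random variable with finitely many values. It is unaffected by changing finitely many labels, and hence almost surely equal to a fixed group $K_i$. Put
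\[
K=\{g\in\Gamma: g|_{F_i}\in K_i\text{ for all }i\}\,.
\]
Then $K$ is almost surely the closure of $L$, and $K^{F_i}=K_i$.

Let $\mathcal S$ be the class of all sections of the groups $K_i$. We claim that, for every $Q\in\mathcal S$ and $\varepsilon>0$, there are a finite set $W\subseteq\Omega$, a permutation group $P\in\mathcal S$ on $W$, and an epimorphism $\psi\colon P\to Q$ with
\begin{equation}
\label{eq:resilient}
\Pr[\psi(P_{c|_W})=Q]>1-\varepsilon\,.
\end{equation}

Write $Q$ as a quotient of a subgroup of some $K_i$, and let $H$ be the preimage of this subgroup in $K$. We obtain an epimorphism $H\to Q$ that depends only on the action on $F_i$. For sufficiently large $j$, we have $L_j\leq K$ and $(L_j)^{F_i}=K_i$ with probability greater than $1-\varepsilon$. In this event $L_j\cap H$ is mapped onto $Q$.

Next, there is a $k>j$ such that
\begin{equation}
\label{eq:layer}
\Gamma_{(F_k\setminus F_j)}\leq\Gamma_{(F_i)}\,.
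\end{equation}
Otherwise, by compactness, some element would act nontrivially on $F_i$ and fix every point outside $F_j$, which infinite motion forbids. Put $W=F_k\setminus F_j$ and $P=H^W$. Then $P$ is a section of $K_k$, and by (\ref{eq:layer}) our epimorphism factors through an epimorphism $\psi\colon P\to Q$. The elements of $L_j\cap H$ preserve $c$ on $W$, which proves (\ref{eq:resilient}).

Suppose that $\mathcal S$ contains a monolithic group. By (\ref{eq:resilient}) and Lemma \ref{lem:primitive}, each monolithic $Q\in\mathcal S$ is a quotient of a primitive group in $\mathcal S$ of degree at most $n_0$, with all set stabilizers mapping onto $Q$. In particular $|Q|\leq n_0!$, so we can choose $Q$ of maximal order. But then Lemma \ref{lem:larger} provides a larger monolithic group in $\mathcal S$, a contradiction.

Thus $\mathcal S$ contains no nonabelian simple group, and all its members are solvable. Now (\ref{eq:resilient}) with $\varepsilon=1/2$ and Lemma \ref{lem:length} give $K_i^{(d)}=1$ for all $i$. Hence $K^{(d)}=1$. \qed

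The following consequence is not needed later. It is the group-theoretic form of Babai's theorem \cite[Theorem 1.2]{ba-22}, see also \cite{le-22}, now obtained without the classification. The step that lowers the derived length is Babai's.

\begin{cor}
Every compact permutation group $\Gamma$ on $\Omega$ with infinite motion admits a $2$-coloring with trivial stabilizer.
\end{cor}

\prf By (\ref{eq:layer}) there are disjoint finite invariant sets $W_1,W_2,\ldots$ with $\Gamma_{(W_i)}\leq\Gamma_{(F_i)}$. On the union of any infinitely many of them, $\Gamma$ acts faithfully as a compact group with infinite motion. Take $d+1$ disjoint unions of this kind, where $d$ belongs to $a=1/2$. By Theorem \ref{thm:solvable}, the first one has a $2$-coloring whose stabilizer has derived length at most $d$.

As long as the stabilizer is nontrivial, let $A$ be the last nontrivial term of its derived series. In the next union, give color $1$ to exactly one point of each orbit of $A$. An element of the abelian group $A$ that fixes a point fixes its whole orbit. So the new stabilizer meets $A$ trivially and has smaller derived length. After at most $d$ steps it is trivial, and the remaining points can be colored arbitrarily. \qed

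\section{Graphs with infinite motion}
\label{sec:graphs}

Theorem \ref{thm:solvable} holds for every $a<1$. Nevertheless, a strongly biased labeling may fail to distinguish a graph. Our example is a variant of the construction of Cai, F\"urer, and Immerman \cite{cafuim-92}, applied to a tree.

\begin{thm}
\label{thm:example}
There is an infinite, connected, $6$-regular graph $G$ with infinite motion and the following property. If its vertices are labeled independently according to a distribution with $s=\sum_ip_i^2>1/\sqrt2$, then the labeling is almost surely not distinguishing.
\end{thm}

\prf Let $T$ be the $3$-regular tree, with an arbitrary root. Assign to each edge $e$ a nonzero linear form $\chi_e$ on $\mathbb F_2^2$, so that all three such forms occur at every vertex. Let $\V(G)=\V(T)\times\mathbb F_2^2$, and join $(t,x)$ to $(t',x')$ if $e=tt'$ is an edge of $T$ and $\chi_e(x)=\chi_e(x')$. This graph is $6$-regular. Any two vertices over the same $t$ have a common neighbor, so it is connected.

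Suppose that a nontrivial automorphism $g$ has finite support. Choose a moved vertex $(t,x)$ with $t$ as far from the root as possible, and two children $t_1,t_2$ of $t$. All vertices over $t_1$ and $t_2$ are fixed, so $g(t,x)$ has the same neighbors among them as $(t,x)$. Hence $g(t,x)=(t,x')$, where $x$ and $x'$ agree under two independent linear forms. Thus $x'=x$, a contradiction. So $G$ has infinite motion.

Let $R$ be a two-sided infinite path in $T$. For $t$ on $R$, let $y_t$ be the nonzero vector in the kernel of $\chi_e$, where $e$ is the edge at $t$ that is not in $R$. Put $y_t=0$ for all other $t$. For every edge $e$ at $t$ we have $\chi_e(y_t)=1$ if and only if $e$ is in $R$. Therefore $(t,x)\mapsto(t,x+y_t)$ is a nontrivial automorphism of $G$.

The vector $y_t$ depends only on the two edges of $R$ at $t$. Call a pair of edges at $t$ \emph{open} if the corresponding translation preserves the labels over $t$. This has probability $s^2$ and depends only on these four labels. The edges that can be reached from a given edge by moving away from the root through open pairs form a Galton--Watson process of mean $2s^2>1$. It survives with some probability $\eta>0$. So, for each $t$ other than the root, the subtree formed by $t$ and its descendants contains, with probability at least $s^2\eta^2$, a two-sided infinite path in which all pairs of consecutive edges are open. There are infinitely many disjoint subtrees of this kind. Hence such a path exists almost surely, and its automorphism preserves the labeling. \qed

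We now show that no abelian group of automorphisms does better than the one in this example. The idea is to follow an automorphism from orbit to orbit, always choosing an orbit on which it is forced to act nontrivially.

\begin{lem}
\label{lem:abelian}
Let $G$ be a countably infinite graph with infinite motion, and $A$ a compact abelian subgroup of $\Aut(G)$. If the random labeling $c$ satisfies \textup{(\ref{eq:main})}, then almost surely no nontrivial element of $A$ almost preserves $c$.
\end{lem}

\prf The elements of $A$ that preserve $c$ outside a given finite invariant set form a closed subgroup. Like every abelian profinite group, it is the product of its Sylow subgroups, and these lie in the Sylow subgroups of $A$. Since there are only countably many primes, we may assume that $A$ is a pro-$q$ group for a prime $q$. Then $A$ induces a regular $q$-group on each of its orbits.

A \emph{state} is a pair $(F,\pi)$, where $F$ is a finite invariant set and $\pi\in A^F\setminus\{\id\}$. Fix a state $(F_0,\pi_0)$, and let $\mathcal E$ be the event that some element of $A$ extends $\pi_0$ and preserves $c$ outside $F_0$. By compactness, $\mathcal E$ is a closed set of labelings. As there are only countably many states, it suffices to show that $\Pr[\mathcal E]=0$.

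Let $(F,\pi)$ be a state. If we extend $\pi$ by the identity outside $F$, we obtain a nontrivial permutation of finite motion, which cannot be an automorphism. It does preserve adjacency inside $F$ and outside $F$. So there are $x\in F$ and $y\notin F$ such that $y$ is adjacent to exactly one of $x$ and $\pi x$. Consequently, \emph{every} automorphism that extends $\pi$ moves $y$. We fix such a $y$ for each state and denote its orbit under $A$ by $O=O(F,\pi)$. The \emph{successors} of $(F,\pi)$ are the states $(F\cup O,\pi')$ in which $\pi'$ extends $\pi$. Starting from $(F_0,\pi_0)$, this defines a rooted tree of states that does not depend on $c$.

Call a state $(F,\pi)$ of this tree \emph{alive} if $\pi$ preserves $c$ on $F\setminus F_0$, and let its \emph{weight} be the probability that it is alive. We claim that the total weight of the successors of a state is at most the weight of that state.

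Put $n=|O|$. The restrictions $\pi'|_O$ of the successors form a coset of a subgroup of $A^O$. This coset does not contain the identity, so the subgroup is proper. Since $|A^O|=n$, there are at most $n/q$ successors, and none of them has a fixed point in $O$. By the Cauchy--Schwarz inequality and (\ref{eq:main}), the probability that $c$ is constant on a cycle $(v_1\ldots v_j)$ with $j\geq2$ is
\[
\sum_i\prod_{h=1}^j\Pr[c(v_h)=i]\leq\prod_{h=1}^j\Bigl(\sum_i\Pr[c(v_h)=i]^2\Bigr)^{1/2}\leq2^{-j/4}\,.
\]
So each successor preserves $c$ on $O$ with probability at most $2^{-n/4}$, independently of the labels on $F$. The claim now follows from
\begin{equation}
\label{eq:critical}
\frac nq\,2^{-n/4}\leq1\,.
\end{equation}
For $q\geq3$ this holds because $n2^{-n/4}\leq4/(e\ln2)<3$. For $q=2$ we have $n=2^k$ with $k\in\mathbb N$, and (\ref{eq:critical}) is the true inequality $k-1\leq2^{k-2}$.

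Equality can occur in (\ref{eq:critical}), so one more argument is needed. Let $F_0\subset F_1\subset\cdots$ be finite invariant sets with union $\V(G)$. Let $\mathcal Y_t$ be the finite set of those states $(F,\pi)$ of the tree for which $F\subseteq F_t$ and $O(F,\pi)\cap F_t=\varnothing$. Every infinite path from the root meets $\mathcal Y_t$, and no member of $\mathcal Y_t$ is a descendant of another. The number $Y_t$ of states in $\mathcal Y_t$ that are alive depends only on $c|_{F_t}$, and by our claim its expectation is at most $1$. Fatou's lemma shows that
\begin{equation}
\label{eq:fatou}
\liminf_{t\to\infty}Y_t<\infty\quad\text{almost surely.}
\end{equation}

Suppose that $\mathcal E$ occurs, and let $g\in A$ be a witness. Restrictions of $g$ form an infinite path from the root, and all its states are alive. Let $(F,\pi)$ be the one in $\mathcal Y_t$. On $O(F,\pi)$, the permutation $g$ preserves $c$ and all its cycle lengths are divisible by $q$. So the number of occurrences of every label on this orbit is divisible by $q$.

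A given orbit has this divisibility property with probability at most $a=2^{-1/4}$, because once all labels but one are known, at most one value of the last label achieves it. The orbits that belong to the states of $\mathcal Y_t$ lie outside $F_t$, and any two of them are equal or disjoint. Hence
\[
\Pr\bigl[\,\mathcal E\text{ fails}\bigm|c|_{F_t}\bigr]\geq(1-a)^{Y_t}\,.
\]
By L\'evy's zero-one law, the left side tends to $0$ almost everywhere on $\mathcal E$. Thus $Y_t\to\infty$ almost everywhere on $\mathcal E$, and (\ref{eq:fatou}) gives $\Pr[\mathcal E]=0$. \qed

We can now prove the main result.

\begin{thm}
\label{thm:main}
Let $G$ be a countably infinite graph with infinite motion. Suppose that $G$ is locally finite, or that $\Aut(G)$ is locally compact. If the vertices of $G$ receive independent labels $c(v)$ with
\[
\sum_i\Pr[c(v)=i]^2\leq\frac1{\sqrt2}\qquad\text{for every }v\in\V(G),
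\]
then $c$ is almost surely distinguishing.
\end{thm}

\prf Assume first that $\Aut(G)$ is locally compact. By Lemma \ref{lem:compact} it suffices to show that $\Gamma_c=1$ almost surely for each fixed compact subgroup $\Gamma\leq\Aut(G)$. Let $L$ and $K$ be as in Theorem \ref{thm:solvable}. Since $\Gamma_c\leq L\leq K$ almost surely, we only have to prove that $K=1$.

Suppose not. As $K$ is solvable, there is a largest $j\geq0$ with $K^{(j)}\neq1$. The closure $A$ of $K^{(j)}$ is a compact abelian group, and it is not random. The property of having derived length at most $j$ is expressed by a commutator identity, so it passes from a group to its closure. Since $L$ is almost surely dense in $K$, it follows that $L^{(j)}$ is almost surely a nontrivial subgroup of $A$. Its elements almost preserve $c$, which contradicts Lemma \ref{lem:abelian}.

Now let $G$ be locally finite, but not necessarily connected. By infinite motion, its finite components have no nontrivial automorphisms and are pairwise nonisomorphic, so every automorphism fixes them pointwise. By the first part, $c$ almost surely distinguishes each infinite component. Finally, let $u$ and $v$ lie in different infinite components. If an automorphism preserves $c$ and maps $u$ to $v$, then for every $n$ the spheres of radius $n$ around $u$ and $v$ have the same sum of labels. By Lemma \ref{lem:sums}(ii) and independence this has probability $0$, and there are only countably many such pairs $u,v$. \qed

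The assumptions on $G$ besides infinite motion cannot simply be dropped. Lehner and M\"oller \cite{lemo-15} constructed a countable graph with infinite motion that has no distinguishing labeling with finitely many labels.

\begin{cor}
\label{cor:threshold}
For a probability distribution $(p_1,p_2,\ldots)$ the following are equivalent.
\begin{enumerate}
\item[\rm(i)] For every infinite, locally finite, connected graph with infinite motion, independent labels with this distribution are almost surely distinguishing.
\item[\rm(ii)] $\sum_ip_i^2\leq1/\sqrt2$.
\end{enumerate}
For two colors with probabilities $p$ and $1-p$, the condition is $|p-\frac12|\leq\frac12\sqrt{\sqrt2-1}$. In particular, the Random Coloring Conjecture is true.
\end{cor}

\prf Combine Theorems \ref{thm:example} and \ref{thm:main}, and note that $p^2+(1-p)^2=\frac12+2(p-\frac12)^2$. \qed

\end{document}
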